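\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb,amsmath,geometry,hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\one}{\mathbf 1}
\newcommand{\ep}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\begin{document}
\title[Relaxation for the Boltzmann--Fermi--Dirac equation]{Exponential relaxation and the $T^2$ law for the Boltzmann--Fermi--Dirac equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every finite-energy conservative solution of the homogeneous Boltzmann--Fermi--Dirac equation for hard spheres converges exponentially to equilibrium, at any positive temperature $T$. The optimal rate is the spectral gap of the linearized operator. In the natural scaling the estimate is uniform as $T\to0$, and the rate is asymptotic to $\frac{2\pi^4}{7}(\sqrt{217}-5)T^2$. This establishes the $T^2$ law of Fermi liquid theory for the nonlinear equation with arbitrary data. The uniformity comes from a ternary angular averaging estimate for the decay of an excitation of the Fermi sea into three excitations.
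\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The Boltzmann--Fermi--Dirac equation \cite{No,UU} for a spatially homogeneous gas of hard spheres is
\begin{equation}\label{BFD}
\partial_tf=Q[f]:=\frac14\int_{\R^3\times\Sp}|v-v_*|\big(f'f_*'(1-f)(1-f_*)-ff_*(1-f')(1-f_*')\big)\,d\sigma\,dv_*,
\end{equation}
where $v',v_*'=\frac12(v+v_*\pm|v-v_*|\sigma)$. The unknown $f(t,v)\in[0,1]$ is an occupation number, and the factors $1-f$ express the Pauli principle. The quartic terms cancel, so $Q$ is the sum of the classical binary operator and a cubic operator. The equilibria are the Fermi--Dirac distributions
\begin{equation}\label{FD}
F(v)=\Big(1+\exp\frac{\frac12|v-\bar v|^2-\mu}{T}\Big)^{-1},\qquad T>0,\ \mu\in\R,\ \bar v\in\R^3,
\end{equation}
and their limits at $T=0$, the indicators of balls.

At low temperature almost all collisions are blocked. Landau's theory of Fermi liquids predicts that the gas then relaxes on the time scale $T^{-2}$; see \cite{AK,BP}. The prediction is obtained by linearizing \eqref{BFD} and formally placing all velocities on the Fermi sphere. The resulting operator was solved exactly in \cite{BS,JSW}. We ask whether this picture holds for the nonlinear equation, for data that need not be close to equilibrium.

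For the classical Boltzmann equation with hard spheres, Mouhot \cite{Mo} proved convergence at the rate given by the spectral gap. Less is known for \eqref{BFD}. Following the work of Dolbeault \cite{Do}, Lu \cite{Lu} proved generation of moments, classified the equilibria and studied weak convergence. Lu and Wennberg \cite{LW} proved stability, and strong convergence at high temperature. Liu and Lu \cite{LL} obtained strong convergence for general data. Borsoni and Lods \cite{BL}, using the entropy inequalities of \cite{Bor}, found an algebraic rate when the quantum parameter is small, a regime in which $f$ stays away from $1$. For the Landau--Fermi--Dirac equation, exponential convergence under a similar restriction is in \cite{ABL}. To our knowledge, neither an exponential rate for general data at low temperature nor a relaxation estimate uniform as $T\to0$ has been proved for \eqref{BFD}.

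We show the following (Theorems \ref{thm gap} and \ref{thm main}).
\begin{itemize}
\item At every temperature, all solutions converge exponentially. Every rate below the spectral gap $\lambda(\mu/T)T^2$ is attained, and no larger rate holds uniformly in the data.
\item There are absolute constants $C,\mu_*$ such that, if $\mu/T\ge\mu_*$, every solution with equilibrium \eqref{FD} satisfies
\begin{equation}\label{intro bound}
\|f(t)-F\|_{L^1}\le C\,T\sqrt\mu\;e^{-\lambda(\mu/T)T^2t},\qquad t\ge T^{-2}.
\end{equation}
Here $T\sqrt\mu$ is the order of the number of thermally excited particles.
\item As $\mu/T\to\infty$, we have $\lambda(\mu/T)\to\frac{2\pi^4}{7}(\sqrt{217}-5)$.
\end{itemize}

The usual velocity moments cannot give \eqref{intro bound}, because they do not resolve the shell of width $T$ around the Fermi sphere. We use instead the moments of the \emph{excitations}, that is, of the particles outside the Fermi ball and the holes inside it. The idea for estimating them comes from the work of Ampatzoglou, Gamba, Pavlovi\'c and Taskovi\'c \cite{AGPT} on the binary-ternary Boltzmann equation. Extending the binary estimates of \cite{Bo,BGP}, they write the three outgoing energies of a ternary collision as fractions of the total energy, and obtain coercivity by averaging powers of these fractions. The collisions in \eqref{BFD} are binary. However, when an excitation hits a particle of the Fermi sea, it is replaced by three excitations that share its energy. Ternary averaging therefore applies. It gives moment bounds independent of the temperature (Theorem \ref{thm moments}), and it controls the linearized operator in polynomially weighted spaces.

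With these bounds at hand, convergence is proved in two phases.
\begin{enumerate}
\item Phase 1: entropy production brings the solution close to equilibrium within a time $O(T^{-2})$. This is a compactness argument in which the temperature may tend to zero. It uses the positivity of a quartic collision form, an idea from \cite{LL}.
\item Phase 2: close to equilibrium the linearized flow takes over. We estimate it by the splitting method of \cite{Mo,GMM}, with constants independent of the temperature.
\end{enumerate}

\subsection*{Organization of the paper}
Section \ref{sec main} fixes the notation and states the results. Section \ref{sec avg} contains the angular averaging estimates, and Section \ref{sec op} applies them to the collision operator. Moments are generated in Section \ref{sec mom}. The linearized operator is studied in Section \ref{sec lin}, and convergence is proved in Section \ref{sec conv}. The Appendix classifies the equilibria of the limiting model on the Fermi sphere.

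\section{Notation and main results}\label{sec main}

\subsection{Vocabulary}
We write $v_1,v_2,v_3,v_4$ for $v,v_*,v',v_*'$, and $f_j=f(v_j)$, $\bar f=1-f$. Let
\begin{align*}
d\Gamma_{v_1}&=\tfrac14|v_1-v_2|\,d\sigma\,dv_2\\
&=\delta(v_1+v_2-v_3-v_4)\,\delta\big(\tfrac12(|v_1|^2+|v_2|^2-|v_3|^2-|v_4|^2)\big)\,dv_2dv_3dv_4,
\end{align*}
and $d\Gamma=d\Gamma_{v_1}dv_1$. The measure $\Gamma$ is invariant under the exchanges $1\leftrightarrow2$, $3\leftrightarrow4$ and $(1,2)\leftrightarrow(3,4)$. With $A=f_1f_2\bar f_3\bar f_4$ and $A'=\bar f_1\bar f_2f_3f_4$ we have $Q[f](v_1)=\int(A'-A)\,d\Gamma_{v_1}$ and
\begin{equation}\label{cubic}
A-A'=f_1f_2(1-f_3-f_4)-f_3f_4(1-f_1-f_2).
\end{equation}
The weak form of the operator is
\begin{equation}\label{weak}
\int Q[f]\phi\,dv=\frac12\int A\,(\phi_3+\phi_4-\phi_1-\phi_2)\,d\Gamma .
\end{equation}

\subsection{Solutions and normalization}
Call $f_0$ \emph{admissible} if $0\le f_0\le1$ and $0<\int f_0(1+|v|^2)\,dv<\infty$. We use the following results of \cite{Lu,LW}.
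\begin{enumerate}
\item[(L1)] An admissible datum has a unique mild solution $0\le f\le1$ that conserves mass, momentum and energy. Each polynomial moment of $f$ is locally bounded on $(0,\infty)$, and on $[0,\infty)$ if all moments of $f_0$ are finite. The entropy $-\int(f\log f+\bar f\log\bar f)\,dv$ increases at the rate $\frac14\int(A-A')\log(A/A')\,d\Gamma$.
\item[(L2)] The admissible functions with $A=A'$ $\Gamma$-a.e.\ are the functions \eqref{FD} and the indicators of balls. Every admissible $f_0$ has the mass, momentum and energy of exactly one of them. That one is an indicator only if it equals $f_0$.
\end{enumerate}
``Solution'' always means the solution in (L1). It is locally Lipschitz from $(0,\infty)$ into every polynomially weighted $L^1$ space, and differential relations are understood for a.e.\ $t$. Indicators of balls are stationary, and we exclude them from now on.

Equation \eqref{BFD} is invariant under $f(t,v)\mapsto f(T^{-2}t,\bar v+\sqrt T\,v)$. This changes the parameters $(\bar v,T,\mu)$ into $(0,1,\mu/T)$. We therefore assume $\bar v=0$ and $T=1$, so that \emph{low temperature means $\mu\to\infty$}. Put
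\[
v=r\omega,\quad \omega\in\Sp,\qquad x=\tfrac12r^2-\mu,\qquad \jb x=1+|x|,\qquad p=\sqrt{2\max\{|\mu|,1\}} .
\]
Then $F=(1+e^x)^{-1}$. For $\mu\ge1$, $p$ is the radius of the Fermi ball $\{x<0\}$. We use the measure and norms
\[
dm=\frac{dv}p=\frac rp\,dx\,d\omega,\qquad \|g\|_k=\int|g|\jb x^k\,dm,
\]
and denote the corresponding spaces by $L^1_k$. Integrals in $x$ run over $x>-\mu$.

We fix $\mu_0\in\R$ and assume $\mu\ge\mu_0$. Unless stated otherwise, the constants $c,C>0$ may depend on $\mu_0$, but not on $\mu$ or on the solution.

The \emph{excitation density} is $n=|f-\one_{\{x<0\}}|$. Since $n|x|=(f-\one_{\{x<0\}})x$, the integral $\int n|x|\,dm$ is conserved and equals its value at $F$. Also $m(\{|x|\le1\})\le C$. Hence
\begin{equation}\label{energy}
\|n(t)\|_1\le C .
\end{equation}

\subsection{The linearized operator}
Let $s=\sqrt{F\bar F}=1/(2\cosh\frac x2)$ and $f=F+h$. Expanding \eqref{cubic} gives
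\begin{equation}\label{expansion}
A-A'=\sum_{J\subset\{1,2,3,4\},\ 1\le|J|\le3}c_J\prod_{j\in J}h_j,
\end{equation}
where $c_J$ is a polynomial in the $F_i$ with $i\notin J$. In particular $c_{\{2,3,4\}}=1$ and
\[
c_{\{1\}}=\rho:=F_2\bar F_3\bar F_4+\bar F_2F_3F_4=\frac{s_2s_3s_4}{s_1}.
\]
We write $Q[F+h]=Lh+\mathcal N(h)$, where $L$ collects the terms with $|J|=1$. Then $L=-\nu+K$, where $K$ is an integral operator and
\begin{equation}\label{nuK}
\nu(v_1)=\int\rho\,d\Gamma_{v_1},\qquad \int K(v,v_1)\phi(v)\,dv=\int\rho\,(\phi_3+\phi_4-\phi_2)\,d\Gamma_{v_1}.
\end{equation}
In $\mathcal H=L^2(s^{-2}dm)$, with $h=s^2\phi$,
\begin{equation}\label{form}
-\langle Lh,h\rangle_{\mathcal H}=\frac1{4p}\int s_1s_2s_3s_4\,(\phi_1+\phi_2-\phi_3-\phi_4)^2\,d\Gamma .
\end{equation}
So the kernel of $L$ is $s^2\operatorname{span}\{1,v,|v|^2\}$, which has dimension five. Let $\Pi$ be the orthogonal projection on it. The \emph{spectral gap} $\lambda(\mu)$ is the infimum of \eqref{form} over unit vectors with $\Pi h=0$. We also put $\nu_0(\mu)=\operatorname{ess\,inf}\nu$.

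\subsection{Main results}
The first result says that, after a time of order $T^{-2}$, the excitation energies are of order $T$.

\begin{theorem}\label{thm moments}
For every integer $k\ge2$ there is $C=C(k,\mu_0)$ such that every solution with $\mu\ge\mu_0$ satisfies the following.
\begin{enumerate}
\item[(a)] (Generation) $\|n(t)\|_k\le C(1+t^{-2(k-1)})$ for $t>0$.
\item[(b)] (Propagation) If all moments of $f_0$ are finite, then $\|n(t)\|_k\le C(1+\|n(0)\|_k)$ for $t\ge0$.
\end{enumerate}
\end{theorem}

The second result identifies the spectral gap at low temperature.

\begin{theorem}\label{thm gap}
We have $c\le\lambda(\mu)\le\nu_0(\mu)\le C$ for $\mu\ge\mu_0$. Moreover,
\[
\lim_{\mu\to\infty}\nu_0(\mu)=4\pi^4,\qquad \lim_{\mu\to\infty}\lambda(\mu)=4\pi^4\,\frac{\sqrt{217}-5}{14}.
\]
\end{theorem}

The main result is that this gap governs all solutions.

\begin{theorem}\label{thm main}
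Let $k\ge0$.
\begin{enumerate}
\item[(a)] (All temperatures) For $\mu_0\in\R$ and $\ep\in(0,1)$ there is $C=C(k,\mu_0,\ep)$ such that every solution with $\mu\ge\mu_0$ satisfies
\[
\|f(t)-F\|_k\le Ce^{-(1-\ep)\lambda(\mu)t},\qquad t\ge1 .
\]
\item[(b)] (Low temperatures) There is an absolute constant $\mu_*$ such that, for $\mu\ge\mu_*$, the same estimate holds with $\ep=0$ and $C=C(k)$.
\item[(c)] (Optimality) Fix $\mu$ and $\lambda'>\lambda(\mu)$. There is no $C$ such that $\|f(t)-F\|_0\le Ce^{-\lambda't}$ for all $t\ge1$ and all solutions with equilibrium $F$.
\end{enumerate}
\end{theorem}

Undoing the normalization in (b) gives \eqref{intro bound}.

\begin{remark}
The data need no regularity, no moment beyond the energy, and no distance from the values $0$ and $1$. The prefactor $C$ in Theorem \ref{thm main} is not explicit, because Phase 1 uses compactness. We treat only the hard-sphere kernel.
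\end{remark}

\section{Angular averaging estimates}\label{sec avg}

\subsection{Marginals of the collision measure}
We first average over directions at fixed energies. The formulas in the next lemma are standard in quantum kinetic theory. Let $d_{ij}=|v_i+v_j|$ if $\{i,j\}$ is $\{1,2\}$ or $\{3,4\}$, and $d_{ij}=|v_i-v_j|$ otherwise.

\begin{lemma}
Let $\{i,j,a,b\}=\{1,2,3,4\}$ and $G\ge0$. With the remaining energy determined by $x_1+x_2=x_3+x_4$, and all energies larger than $-\mu$,
\begin{align}
\int G(v_i,v_j,x_a)\,d\Gamma&=2\pi\int G\,\one_{\{|r_a-r_b|\le d_{ij}\le r_a+r_b\}}\frac{dv_i\,dv_j\,dx_a}{d_{ij}},\label{pair}\\
\int G(x_2,x_3,x_4)\,d\Gamma_{v_1}&=8\pi^2\int G\,\frac{\min_jr_j}{r_1}\,dx_2\,dx_3.\label{single}
\end{align}
For $i=1$, \eqref{pair} also holds at fixed $v_1$, with $\Gamma_{v_1}$ in place of $\Gamma$.
\end{lemma}

\begin{proof}
We have $dv=r\,dx\,d\omega$, and integration in the polar angle gives
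\begin{equation}\label{spheres}
\int r_ar_b\,\delta(r_a\omega_a\pm r_b\omega_b-q)\,d\omega_ad\omega_b=\frac{2\pi}{|q|}\one_{\{|r_a-r_b|\le|q|\le r_a+r_b\}} .
\end{equation}
This proves \eqref{pair}. Take $(i,j)=(1,3)$. The image of $r_3\,d\omega_3/d_{13}$ under $d_{13}$ is $2\pi/r_1$ times Lebesgue measure on $[|r_1-r_3|,r_1+r_3]$. Since $|r_1^2-r_3^2|=|r_2^2-r_4^2|$, this interval and $[|r_2-r_4|,r_2+r_4]$ are nested. The smaller one has length $2\min_jr_j$, which gives \eqref{single}.
\end{proof}

The singularity in \eqref{pair} is controlled by the Pauli bound.

\begin{lemma}
If $0\le g\le1$ and $a\ge0$, then for every $j$
\begin{equation}\label{potential}
\sup_{v'}\int\frac{a(x)g(v)}{|v-v'|}\,dv\le C\|g\|_j^{1/2}\Big(\int a(x)^2\jb x^{-j}\frac pr\,dx\Big)^{1/2}.
\end{equation}
Moreover $\int\jb x^{-2}\frac pr\,dx\le C$. For $X,\mu\ge1$,
\begin{equation}\label{elementary}
\int_{|x|\le X}\jb x\frac pr\,dx\le CX^2,\qquad\int_{|x|\le X}\jb x^{-1}\frac pr\,dx\le C\log(2+\min\{X,\mu\}).
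\end{equation}
\end{lemma}

\begin{proof}
We have $|v-v'|\ge\frac12r|\omega-\omega'|$. Put $N(x)=\int g\,d\omega$. Splitting the sphere at $|\omega-\omega'|=\sqrt N$ gives $\int g\,|\omega-\omega'|^{-1}d\omega\le C\sqrt N$. So the left side of \eqref{potential} is at most $C\int a\sqrt N\,dx$, and Cauchy--Schwarz gives \eqref{potential}.

For the other bounds, let $\mu\ge1$. Use $r\asymp p$ on $|x|\le\mu/2$, $r\asymp\sqrt x$ on $x\ge\mu/2$, and $\jb x\asymp p^2$, $dx/r=dr$ on $x\le-\mu/2$. For $\mu_0\le\mu\le1$, the bound on $\int\jb x^{-2}\frac pr\,dx$ follows from $dx/r=dr$.
\end{proof}

\subsection{Ternary averaging for excitations}
Fix $v_1$, let $X=|x_1|$, and define the signed energies
\[
(y_1,y_2,y_3,y_4)=\operatorname{sgn}(x_1)\,(x_1,x_2,-x_3,-x_4).
\]
Then $y_1=X$ and $\sum y_j=0$. Consider the collision that removes the excitation at $v_1$. Its occupation factor is $A$ if $x_1>0$ and $A'$ if $x_1<0$. In both cases the factor equals $g_1g_2g_3g_4$, where
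\[
g_j=n_j\ \text{ if }y_j>0,\qquad g_j=1-n_j\ \text{ if }y_j<0 .
\]
Thus an excitation of energy $|y_j|$ is removed if $y_j>0$ and created if $y_j<0$.

On the \emph{decay set} $\mathcal D=\{y_2,y_3,y_4<0\}$, the three new energies are fractions of the old one:
\[
|x_j|=\theta_jX,\qquad\theta_2+\theta_3+\theta_4=1 .
\]
Up to null sets, the rest of $\{y_1=\max_jy_j\}$ is the union of the sets
\[
\mathcal M_b=\{0<y_b=\max(y_2,y_3,y_4)\le X\},\qquad b=2,3,4 .
\]
The role of the collision frequency is played by
\[
\Lambda(v)=\min\{\jb x^2,\ p^3\jb x^{1/2}\}\ \ge\ \jb x^{1/2}.
\]

\begin{lemma}\label{lem ternary}
Let $\mu\ge1$, and let $0\le n\le1$ satisfy \eqref{energy}. Put $Y=\min\{X,\mu\}$ and $\Lambda=\Lambda(v_1)$. For $X\ge1$ and $k\ge2$,
\begin{equation}\label{coercive}
\int_{\mathcal D}\big(1-\theta_2^k-\theta_3^k-\theta_4^k\big)\prod_{j=2}^4(1-n_j)\,d\Gamma_{v_1}\ge(c-CY^{-1/2})\Lambda .
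\end{equation}
For all $X$ and $b=2,3,4$,
\begin{equation}\label{merging}
\int_{\mathcal M_b}n_b\,y_b\,d\Gamma_{v_1}\le C\Lambda .
\end{equation}
The constants do not depend on $k$.
\end{lemma}

\begin{proof}
Note that $\Lambda\ge Y^2$. If $X\le4\mu$, then $\Lambda\asymp\jb X^2$. If $X>4\mu$, then $x_1>0$, $r_1\asymp\sqrt X$, $r_1\ge2p$ and $\Lambda\asymp p^3\sqrt X$.

\emph{Proof of \eqref{coercive}.} Let $\mathcal D_0=\{-Y/2<y_2<0,\ -X/4<y_3<-X/8\}\subset\mathcal D$. On this set all fractions are at most $7/8$, so $1-\sum\theta_j^k\ge1/8$. If $x_1>0$, then $\min r_j=r_2\ge p/\sqrt2$ on $\mathcal D_0$. If $x_1<0$, then $Y=X$ and $\min r_j=r_1$. In both cases \eqref{single} gives
\begin{equation}\label{D0}
\Gamma_{v_1}(\mathcal D_0)\ge c\,\frac{pXY}{\sqrt{X+\mu}}\ge c\Lambda .
\end{equation}
Since $\prod(1-n_j)\ge1-\sum n_j$, it remains to show that $\int_{\mathcal D_0}n_j\,d\Gamma_{v_1}\le C\Lambda Y^{-1/2}$.

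For $j=3,4$, use \eqref{pair} with $x_a=x_2$, which ranges over an interval of length $Y/2$. By \eqref{potential} and \eqref{elementary}, the integral is at most $CY\sqrt{\log(2+Y)}$. For $j=2$, use $x_a=x_3$. If $X\le4\mu$, we get the same bound. If $X>4\mu$, then $d_{12}\ge r_1/2$ and $\int n\,dv\le Cp$, so the integral is at most $CXp/r_1\le C\Lambda/Y$. Each of these bounds is sufficient.

\emph{Proof of \eqref{merging}.} On $\mathcal M_b$ all $|x_j|\le3X$. If $X\le4\mu$, then \eqref{pair}, \eqref{potential} and \eqref{elementary} bound the integral by $CX\jb X\le C\Lambda$.

Let $X>4\mu$. For $b=2$ we have $r_2\le r_1$, and the definition of $\Gamma_{v_1}$ gives the bound $Cr_1\int n|x|\,dv\le Cp\sqrt X$. For $b=3,4$, the velocity $v_b$ lies in the Fermi ball. Hence $d_{1b}\ge r_1/2$ and $-\mu\le x_2\le y_b\le\mu$, and \eqref{pair} gives the bound $C\mu p/r_1$. Both bounds are at most $C\Lambda$.
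\end{proof}

\subsection{Ternary averaging in a thermal background}
For the linearized operator we need the average of the $k$-th powers of the fractions to be small when $k$ is large.

\begin{lemma}\label{lem linear avg}
We have $c\Lambda\le\nu\le C\Lambda$. There is $C_0$, independent of $k\ge1$, such that
\begin{equation}\label{linear povzner}
\int|K(v,v_1)|\jb x^k\,dv\le\Big(\frac{C_0}k+\frac{C_k}{\jb{x_1}}\Big)\nu(v_1)\jb{x_1}^k .
\end{equation}
Moreover,
\begin{equation}\label{kernel bound}
|K(v,v_1)|\le C\jb{x_1}e^{(|x_1|-|x|)/2}\,\frac1r\sum_\pm\frac1{|\omega\pm\omega_1|}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathsf e=\sum_{j\ge2}(y_j)_+=\frac12(|x_2|+|x_3|+|x_4|-X)$. Since $s\asymp e^{-|x|/2}$, we have $\rho\asymp e^{-\mathsf e}$.

We begin with the lower bound on $\nu$. For $\mu\ge4$ and $X\ge1$ it follows from \eqref{D0}, because $\mathsf e=0$ on $\mathcal D$. For $\mu\ge4$ and $X\le1$, integrate over $|x_2|,|x_3|\le1$ in \eqref{single}. For $\mu_0\le\mu\le4$ we have $\rho\ge cF_2$, so $\nu\ge c(1+|v_1|)\ge c\Lambda$.

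Let $\Delta(y)=\operatorname{dist}(y,[-X,0])$. The negative parts of $y_2,y_3,y_4$ add up to $X+\mathsf e$. Hence $\Delta(y_j)\le\mathsf e$ for $j\ge2$, and
\begin{equation}\label{rho bound}
\rho\le Ce^{-\Delta(y_j)/2}e^{-\Delta(y_a)/2},\qquad j,a\in\{2,3,4\}.
\end{equation}
We also have $\int_\R e^{-\Delta/2}dy=X+4$ and
\begin{equation}\label{power}
\int_\R\jb y^ke^{-\Delta(y)/2}\,dy\le\frac{\jb X^{k+1}}{k+1}+C_k\jb X^k .
\end{equation}
Since $\Delta(y)\ge|y|-X$, formulas \eqref{nuK}, \eqref{pair} and \eqref{rho bound} give \eqref{kernel bound}.

For \eqref{linear povzner} we must estimate $I_j=\int\rho\jb{x_j}^kd\Gamma_{v_1}$ for $j=2,3,4$. If $X\le4p^2$, then $\Lambda\asymp\jb X^2$. Using \eqref{single} with $\min r_j\le r_1$, and then \eqref{rho bound}, we bound $I_j$ by $C\Lambda/\jb X$ times the integral \eqref{power}.

If $X>4p^2$, then $x_1=X\ge8\max\{|\mu|,1\}$ and $r_1\asymp\sqrt X$. Use $\min r_j\le r_2$, together with $\rho\le Ce^{-(x_2)_+/2}e^{-\Delta(y_j)/2}$ for $j=3,4$. Since $\int r_2e^{-(x_2)_+/2}dx_2\le Cp^3$, the integrals $I_3$ and $I_4$ are again at most $C\Lambda/\jb X$ times \eqref{power}. For $I_2$, note that $\jb{x_2}\le\jb X/2$ when $x_2<0$. This gives $I_2\le(C2^{-k}\jb X^k+C_k)\Lambda$.

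Together with $\nu\ge c\Lambda$, these bounds prove \eqref{linear povzner}. The bound on $I_3$ with $k=0$ gives $\nu\le C\Lambda$.
\end{proof}

\section{Collision operator estimates}\label{sec op}

In this section $f$ is a function, not necessarily a solution. It satisfies $0\le f\le1$, has all moments finite, and has the mass and energy of $F$.

\begin{proposition}\label{prop moment}
There is an absolute constant $\mu_1\ge1$ such that, for every integer $k\ge2$,
\begin{align}
\int Q[f]\,x|x|^{k-1}dm&\le C_k-c\int n|x|^{k+1/2}dm&&\text{if }\mu\ge\mu_1,\label{low}\\
\int Q[f]\,|v|^{2k}dv&\le C_k-c\int f|v|^{2k+1}dv&&\text{if }\mu_0\le\mu\le\mu_1.\label{high}
\end{align}
\end{proposition}

\begin{proof}
Take $\phi(x)=x|x|^{k-1}$ in \eqref{weak}, and split the integral according to which of $x_1,x_2,-x_3,-x_4$ is largest. The first two cases contribute equally, and so do the last two. Exchanging $(1,2)$ with $(3,4)$ in the third case, we obtain
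\[
\int Q[f]\phi\,dv=-\int n_1\int_{\{y_1=\max_j y_j\}}g_2g_3g_4\sum_{j=1}^4\phi(y_j)\,d\Gamma_{v_1}\,dv_1 .
\]
On $\mathcal D$ we have $\sum\phi(y_j)=X^k(1-\sum\theta_j^k)\ge0$. On $\mathcal M_b$ we have $g_2g_3g_4\le n_b$, and the created energies add up to at most $X+2y_b$. Hence, on $\mathcal M_b$,
\[
-\sum\phi(y_j)\le(X+2y_b)^k-X^k\le C_kX^{k-1}y_b .
\]
Lemma \ref{lem ternary} now gives
\[
\int Q[f]\phi\,dm\le C_k+\int_{|x|\ge1}n\Lambda|x|^k\Big(-c+\frac C{\min\{|x|,\mu\}^{1/2}}+\frac{C_k}{|x|}\Big)dm .
\]
If $\mu_1$ is large, the last factor is at most $-c/2$ outside a set $\{|x|\le X_k\}$. That set contributes at most $C_k$. Since $\Lambda\ge|x|^{1/2}$, we get \eqref{low}.

Inequality \eqref{high} is of the type proved in \cite{Lu}; we include the argument to track the constants. In this range the mass of $f$ is bounded below and its energy is bounded above. Let $E=|v_1|^2+|v_2|^2$ and $|v_3|^2=\theta E$. For $\phi=|v|^{2k}$,
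\[
\phi_3+\phi_4-\phi_1-\phi_2=(E^k-\phi_1-\phi_2)-E^k\big(1-\theta^k-(1-\theta)^k\big).
\]
If $|v_2|\le|v_1|$, the first term is at most $C_k|v_1|^{2k-2}|v_2|^2$. So it contributes at most $C_k\int f|v|^{2k-1}dv$.

Under $d\sigma$, the fraction $\theta$ is uniformly distributed on a subinterval of $[0,1]$ centered at $\frac12$. Thus $\theta\in[\frac14,\frac34]$ on at least half of the sphere, and there $1-\theta^k-(1-\theta)^k\ge\frac38$. Choose $R\le C$ so that $\{|v|\le R\}$ carries half of the mass. Since $f\le1$, we have $\sup_{v'}\int f|v-v'|^{-1}dv\le C$. By \eqref{pair},
\[
\int_{\{|v_2|\le R,\ 1/4\le\theta\le3/4\}}f_2(1-f_3-f_4)\,d\Gamma_{v_1}\ge c|v_1|-C .
\]
So the second term contributes at most $\int f|v|^{2k}(C-c|v|)\,dv$. Absorbing the lower powers of $|v|$ gives \eqref{high}.
\end{proof}

\begin{proposition}\label{prop remainder}
If $|h|\le1$ and $k\ge0$, then $\|\mathcal N(h)\|_k\le C_k\|h\|_{k+1}\|h\|_{2k+4}^{1/2}$.
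\end{proposition}

\begin{proof}
We estimate $p^{-1}\int|c_J|\prod_{j\in J}|h_j|\,\jb{x_1}^kd\Gamma$ for $|J|=2,3$.

Let $J=\{i,j\}$, with complement $\{a,b\}$, and put $W=\jb{x_i}+\jb{x_j}$. By \eqref{cubic}, either $|c_J|=|1-F_a-F_b|$ and $|x_a+x_b|\le W$, or $|c_J|=|F_a-F_b|$ and $|x_a-x_b|\le W$. In both cases $|c_J|\le2e^{-(|x_a|-W)_+}$. Hence $\int|c_J|\jb{x_1}^kdx_a\le C_kW^{k+1}$.

If $|J|=3$, then $|c_J|=1$. Split the domain according to the index $a\in J$ for which $|x_a|$ is smallest, and call the other two indices $i,j$. Then $|h_a|\le1$, $|x_a|\le W$ and $\jb{x_1}\le2W$. Integration in $x_a$ again gives $C_kW^{k+1}$.

By \eqref{pair}, every term is therefore bounded by
\[
\frac{C_k}p\int\frac{|h_i|\jb{x_i}^{k+1}\,|h_j|\jb{x_j}^{k+1}}{d_{ij}}\,dv_i\,dv_j .
\]
We conclude by \eqref{potential} and $\int\jb x^{-2}\frac pr\,dx\le C$.
\end{proof}

\section{Generation and propagation of excitation moments}\label{sec mom}

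\begin{proof}[Proof of Theorem \ref{thm moments}]
Put $M_j=\int n|x|^jdm$ if $\mu\ge\mu_1$, and $M_j=\int f|v|^{2j}dv$ otherwise. In both cases $M_1\le C$, and $1+M_k$ is comparable to $1+\|n\|_k$. By (L1), these moments are finite for $t>0$. Proposition \ref{prop moment} and H\"older's inequality between $M_1$ and $M_{k+1/2}$ give
\[
M_k'\le C_k-cM_{k+1/2}\le C_k-c_kM_k^{1+\frac1{2(k-1)}} .
\]
For large $C$, the function $C(1+(t-t_0)^{-2(k-1)})$ is a supersolution on $t>t_0$ and is infinite at $t_0$. Letting $t_0\downarrow0$ proves (a). In case (b), $M_k$ is continuous at $t=0$ by (L1), and the same inequality gives $M_k(t)\le\max\{M_k(0),C\}$.
\end{proof}

\section{The linearized operator}\label{sec lin}

\subsection{The spectral gap}

\begin{proof}[Proof of Theorem \ref{thm gap}]
The map $h\mapsto\sqrt{r/p}\,h/s$ is unitary from $\mathcal H$ onto $L^2((-\mu,\infty)\times\Sp,dx\,d\omega)$. By \eqref{pair}, it transforms $K$ into the operator with the symmetric kernel
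\[
K_\mu=2\pi\sqrt{rr'}\Big(\frac{2w_-}{|v-v'|}-\frac{w_+}{|v+v'|}\Big).
\]
Here $w_\pm$ is the integral of $s(x_a)s(x_b)\,dx_a$ over the set specified in \eqref{pair}. Thus $0\le w_\pm\le w(x\pm x')$, where $w=s*s$ is the convolution on $\R$. Since $|v\pm v'|^2=(r-r')^2+rr'|\omega\pm\omega'|^2$,
\begin{equation}\label{domination}
|K_\mu|\le2\pi\Big(\frac{2w(x-x')}{|\omega-\omega'|}+\frac{w(x+x')}{|\omega+\omega'|}\Big).
\end{equation}
By Schur's test, $K_\mu$ is bounded uniformly in $\mu$. In particular $L$ is self-adjoint on the domain of $\nu$.

\emph{Step 1: bounds at fixed temperature.} Test \eqref{form} on normalized indicators of small sets on which $\nu$ is close to $\nu_0$. As the sets shrink, the contribution of $K$ and the projection on the kernel tend to zero. Hence $\lambda\le\nu_0$, and $\nu_0\le C$ by Lemma \ref{lem linear avg}.

For $\mu$ in a compact set, $s^2\asymp e^{-|v|^2/2}$. So \eqref{form}, and the distance of $\phi$ to the collision invariants in $L^2(s^2dm)$, are comparable to their counterparts for classical hard spheres. The classical operator has a positive spectral gap \cite{BM}. Therefore $\lambda$ is bounded below on compact sets. The uniform lower bound will follow from the limit $\mu\to\infty$.

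\emph{Step 2: convergence of resolvents.} The Fourier transform of $s$ is $\hat s(\xi)=\pi\operatorname{sech}(\pi\xi)$, and $\hat s^3=\frac12(\pi^2-\partial_\xi^2)\hat s$. By \eqref{single} and dominated convergence, as $\mu\to\infty$,
\[
\nu(x)\to\nu_\infty(x):=8\pi^2\frac{(s*s*s)(x)}{s(x)}=4\pi^2(\pi^2+x^2)
\]
locally uniformly. Since $\nu\ge c\jb x^{1/2}$, it follows that $\nu_0\to4\pi^4$. It also follows that, for $z>0$, the function $(\nu+z)^{-1}$, extended by zero to $x<-\mu$, converges uniformly to $(\nu_\infty+z)^{-1}$.

For $\omega\ne\pm\omega'$ and bounded energies, the indicator in \eqref{pair} equals $1$ for large $\mu$. So $K_\mu$, extended by zero, converges to
\[
K_\infty=2\pi\Big(\frac{2w(x-x')}{|\omega-\omega'|}-\frac{w(x+x')}{|\omega+\omega'|}\Big)
\]
for $\omega\ne\pm\omega'$, locally uniformly in $x,x'$. By \eqref{domination} and rotation invariance, $\int|K_\mu-K_\infty|\,dx\,d\omega\to0$ uniformly in $|x'|\le R$ and $\omega'$. Schur's test gives $(K_\mu-K_\infty)\one_{\{|x|\le R\}}\to0$ in operator norm. Since $(\nu+z)^{-1}\le CR^{-1/2}$ for $|x|>R$, we get $K_\mu(\nu+z)^{-1}\to K_\infty(\nu_\infty+z)^{-1}$ in norm. For large $z$,
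\[
(\nu-K_\mu+z)^{-1}=(\nu+z)^{-1}\big(I-K_\mu(\nu+z)^{-1}\big)^{-1},
\]
so these resolvents, extended by zero, converge in norm on $L^2(\R\times\Sp)$. Their sixth max-min values therefore converge. These values are $1/(\lambda(\mu)+z)$, because the kernel of $L$ has dimension five. Hence $\lambda(\mu)$ tends to the sixth min-max value of $\nu_\infty-K_\infty$.

\emph{Step 3: the limiting spectrum.} We use the Fourier method of \cite{BS,JSW}. For a spherical harmonic $Y_\ell$ of degree $\ell$,
\begin{equation}\label{harmonics}
\int_{\Sp}\frac{Y_\ell(\omega')}{|\omega\mp\omega'|}\,d\omega'=(\pm1)^\ell\frac{4\pi}{2\ell+1}Y_\ell(\omega).
\end{equation}
On functions $u(x)Y_\ell(\omega)$ with $u(-x)=\varsigma u(x)$, $\varsigma=\pm1$, the operator $K_\infty$ acts as $u\mapsto8\pi^2a\,w*u$, where
\[
a=\frac{2-\varsigma(-1)^\ell}{2\ell+1}.
\]
In the Fourier variable $\tau=\pi\xi$, the operator $\nu_\infty-K_\infty$ becomes
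\[
4\pi^4\big(1-\partial_\tau^2-\kappa(\kappa+1)\operatorname{sech}^2\tau\big),\qquad\kappa(\kappa+1)=2a,\quad\kappa>0,
\]
acting on functions of parity $\varsigma$. This is a P\"oschl--Teller operator. On $L^2(\R)$, its spectrum below $4\pi^4$ consists of the simple eigenvalues $4\pi^4(1-(\kappa-j)^2)$, for integers $0\le j<\kappa$, with eigenfunctions of parity $(-1)^j$; see \cite[\S23]{LaLi}.

Let $\varsigma=-1$. For $\ell=0$ we have $\kappa=2$, and the only odd eigenfunction has eigenvalue $0$. For $\ell\ge1$ we have $a\le3/5$, so $\kappa<1$ and there is no odd eigenfunction.

Let $\varsigma=1$. For $\ell=0,1$ we have $\kappa=1$, and the only eigenvalue is $0$. For $\ell\ge2$, the largest value of $a$ is $3/7$, attained at $\ell=3$.

So the kernel has dimension $1+1+3=5$. The next eigenvalue corresponds to $\kappa(\kappa+1)=6/7$, that is, $\kappa=(\sqrt{217}-7)/14$. It equals $4\pi^4(1-\kappa^2)=4\pi^4(\sqrt{217}-5)/14$.
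\end{proof}

\subsection{Decay with polynomial weights}
By Cauchy--Schwarz, $\|h\|_k\le C_k\|h\|_{\mathcal H}$. The invariants $1,v/p,x$ are bounded by $C\jb x$. Their Gram matrix in $L^2(s^2dm)$ is continuous in $\mu$, positive definite, and has a positive definite limit as $\mu\to\infty$. Hence $\Pi$ extends to $L^1_k$, $k\ge1$, with norm at most $C_k$.

\begin{proposition}\label{prop linear}
Let $\ep\in(0,1)$ and $\beta=\min\{\lambda,(1-\ep)\nu_0\}$. For every large $k$, depending on $\ep$ and $\mu_0$, the operator $L$ generates a semigroup on $L^1_k$, and
\[
\|e^{tL}g\|_k\le C_{k,\ep}\,e^{-\beta t}\|g\|_k\qquad\text{if }\Pi g=0 .
\]
\end{proposition}

\begin{proof}
Let $\mathcal A$ be the operator with kernel
\[
K(v,v_1)\one_{\{|x_1|\le R_0,\ |x|\le R,\ p|K(v,v_1)|\le R\}},
\]
and put $K'=K-\mathcal A$. We claim that $k$, $R_0$ and $R$ can be chosen, independently of $\mu$, so that
\begin{equation}\label{small}
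\int|K'(v,v_1)|\jb x^kdv\le\frac\ep4\nu(v_1)\jb{x_1}^k .
\end{equation}
For $|x_1|>R_0$ this follows from \eqref{linear povzner}, if first $k$ and then $R_0$ are large. For $|x_1|\le R_0$, use \eqref{kernel bound}. It shows that the functions $p|K(\cdot,v_1)|\jb x^k$ are bounded in $L^{3/2}(dm)$, and that their integrals over $\{|x|>R\}$ tend to zero uniformly. Since $\nu\ge c$, \eqref{small} holds for large $R$.

Let $\gamma=(1-\ep/2)\nu_0$. Then $\nu-\gamma\ge\ep\nu/2$, and \eqref{small} gives
\[
\int_0^\infty e^{\gamma t}\|K'e^{-t\nu}g\|_k\,dt\le\tfrac12\|g\|_k .
\]
By the Miyadera--Voigt theorem \cite[Theorem III.3.14]{EN}, $\mathcal B=-\nu+K'$ generates a semigroup on $L^1_k$, with the domain of $\nu$. Summing its Dyson series gives $\|e^{t\mathcal B}\|\le2e^{-\gamma t}$.

Next, $|\mathcal Ag|\le R\|g\|_0\one_{\{|x|\le R\}}$, so $\|\mathcal Ag\|_{\mathcal H}\le C\|g\|_k$. Thus $L=\mathcal B+\mathcal A$ generates a semigroup on $L^1_k$. It extends the one on $\mathcal H$, by uniqueness for data in the domain, and it commutes with $\Pi$. If $\Pi g=0$, Duhamel's formula gives
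\[
e^{tL}g=(I-\Pi)e^{t\mathcal B}g+\int_0^te^{(t-\tau)L}(I-\Pi)\mathcal Ae^{\tau\mathcal B}g\,d\tau .
\]
The integrand has $\mathcal H$-norm at most $Ce^{-\lambda(t-\tau)}e^{-\gamma\tau}\|g\|_k$. The claim follows, since $\lambda\ge\beta$ and $\gamma-\beta\ge\ep\nu_0/2\ge c\ep$.
\end{proof}

\section{Convergence to equilibrium}\label{sec conv}

\subsection{Phase 1: Reaching a neighborhood of equilibrium}
The goal of this phase is the following statement.

\begin{proposition}\label{prop entry}
For $k\ge0$ and $\delta>0$ there is $t_*=t_*(k,\delta,\mu_0)$ with the following property. Every solution with $\mu\ge\mu_0$ satisfies $\|f(t_0)-F\|_k\le\delta$ at some $t_0\in[1,t_*]$.
\end{proposition}

It follows from a lemma on functions with small entropy production.

\begin{lemma}\label{lem compact}
Let $\mu_N\ge\mu_0$, and let $0\le f^N\le1$ have the mass, momentum and energy of the equilibrium with parameter $\mu_N$. With all notation referring to $\mu_N$, assume that
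\[
\sup_N\|n^N\|_2<\infty,\qquad\frac1p\int(A-A')^2\,d\Gamma\to0 .
\]
Then $\|f^N-F\|_0\to0$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop entry}]
Let $S(f)=-\int(f\log f+\bar f\log\bar f)\,dm\ge0$. By concavity and the conservation laws,
\[
S(f)\le S(F)+\int x(f-F)\,dm=S(F)\le C .
\]
Since $A,A'\le1$, we have $(A-A')\log(A/A')\ge(A-A')^2$. By (L1), there is $t_0\in[1,t_*]$ at which $p^{-1}\int(A-A')^2d\Gamma\le C/(t_*-1)$. By Theorem \ref{thm moments}, $\|n(t_0)\|_j$ and $\|f(t_0)-F\|_j$ are at most $C_j$ for every $j$. Lemma \ref{lem compact} shows that $\|f(t_0)-F\|_0\to0$ as $t_*\to\infty$, uniformly in $\mu$ and in the solution. Interpolation gives the same in $L^1_k$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem compact}]
It is enough to prove the claim along a subsequence. So let $\mu_N\to\mu\in[\mu_0,\infty]$, and put $I=(-\mu,\infty)$. We regard all functions as functions of $(x,\omega)$. With $\tilde r=r/p$,
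\[
\frac{d\Gamma}p=\delta(x_1+x_2-x_3-x_4)\,\delta(\tilde r_1\omega_1+\tilde r_2\omega_2-\tilde r_3\omega_3-\tilde r_4\omega_4)\prod_{j=1}^4\tilde r_j\,dx_j\,d\omega_j .
\]
Call this measure $\Gamma^N$ when the parameter is $\mu_N$. The functions $\tilde r^N(x)$ converge, locally uniformly on $I$, to a positive function $\tilde r^\infty$, which equals $1$ if $\mu=\infty$. Let $\Gamma^\infty$ be the corresponding measure.

\emph{Step 1: weak continuity of trilinear terms.} Let $g_1^N,\dots,g_4^N$ be uniformly bounded real functions, supported in a fixed compact subset of $I\times\Sp$, with weak-$*$ limits $g_j$. Suppose that one of the four is a continuous function $\chi$ independent of $N$. We claim that
\begin{equation}\label{trilinear}
\int\prod_jg_j^N(x_j,\omega_j)\,d\Gamma^N\to\int\prod_jg_j(x_j,\omega_j)\,d\Gamma^\infty .
\end{equation}
Let $[g]_N$ be the image of $g\,\tilde r^Ndx\,d\omega$ under $(x,\omega)\mapsto(x,\tilde r^N\omega)\in\R^4$, and let $E_Ng$ be its Fourier transform. By \eqref{spheres}, $[g]_N*[g']_N$ has a density at $(e,q)\in\R\times\R^3$. It is supported in a fixed compact set and bounded by $C\|g\|_\infty\|g'\|_\infty/|q|$, so it is bounded in $L^2$. Plancherel's theorem gives $\|E_Ng\|_{L^4}\le C\|g\|_\infty$ and
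\begin{equation}\label{plancherel}
\int\prod_jg_j^N\,d\Gamma^N=(2\pi)^{-4}\int_{\R^4}E_Ng_1^N\,E_Ng_2^N\,\overline{E_Ng_3^N\,E_Ng_4^N}.
\end{equation}

The density of $[\chi]_N*[\chi]_N$ is $2\pi/|q|$ times an integral in $x_1$ of the averages of $\chi\otimes\chi$ over the circles $\tilde r_1^N\omega_1+\tilde r_2^N\omega_2=q$. It converges a.e., hence in $L^2$. So $(E_N\chi)^2$ converges in $L^2$, and the $L^4$ norm of $E_N\chi$ outside a large ball is uniformly small. By H\"older's inequality, the part of \eqref{plancherel} outside that ball is uniformly small as well. Inside the ball, $E_Ng_j^N\to E_\infty g_j$ pointwise and boundedly. This proves \eqref{trilinear}.

\emph{Step 2: weak convergence.} Let $g$ be a weak-$*$ limit of $f^N$. Each monomial in \eqref{cubic} omits at least one of the four variables. Testing against products $\prod\chi_j(x_j,\omega_j)$ and using \eqref{trilinear}, we find that $g$ satisfies $A=A'$ $\Gamma^\infty$-a.e. The bound on $\|n^N\|_2$ lets us pass to the limit in the conservation laws:
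\[
\int(g-F)\,\phi\,\tilde r^\infty dx\,d\omega=0\qquad\text{for }\phi=1,\ \tilde r^\infty\omega,\ x .
\]
Hence $g=F$, by (L2) if $\mu<\infty$ and by Lemma \ref{lem equilibria} if $\mu=\infty$.

\emph{Step 3: strong convergence.} Now $h^N=f^N-F$ tends to zero weakly-$*$. We may assume that $(h^N)^2$ also has a weak-$*$ limit. Let $0\le\chi\in C_c(I)$. Multiply \eqref{expansion} by $h^N_1\prod_j\chi(x_j)$ and integrate against $\Gamma^N$. The left side tends to zero by Cauchy--Schwarz.

Suppose $J$ is neither $\{1\}$ nor $\{2,3,4\}$. Then some variable $j\ne1$ carries the weakly null factor $\chi h^N$, and some variable carries no factor $h^N$. By \eqref{trilinear}, the term tends to zero. The term $J=\{2,3,4\}$ equals $(2\pi)^{-4}\|E_N(\chi h^N)\|_{L^4}^4\ge0$. Therefore
\[
\int(h_1^N)^2\,\rho\,\prod_j\chi(x_j)\,d\Gamma^N\to0 .
\]
By \eqref{single}, $\int\rho\,\chi(x_2)\chi(x_3)\chi(x_4)\,d\Gamma_{v_1}$ is bounded below on compact subsets of $\{\chi>0\}$, uniformly for large $N$. So $h^N\to0$ in $L^2_{\rm loc}(I\times\Sp)$. Since $|h^N|\le1$ and $\|h^N\|_2$ is bounded, $\|h^N\|_0\to0$.
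\end{proof}

\subsection{Phase 2: Exponential decay}

\begin{proof}[Proof of Theorem \ref{thm main}]
\emph{Proof of (a).} Let $\beta$ be as in Proposition \ref{prop linear}. By Theorem \ref{thm gap}, $(1-\ep)\lambda\le\beta$ and $c_\ep\le\beta\le C$. We may assume that $k$ is large. Let $h=f-F$. By Theorem \ref{thm moments}, $\|h(t)\|_j\le C_j$ for all $j$ and $t\ge1$. Proposition \ref{prop remainder} and the inequality $\|h\|_j\le\|h\|_0^{5/6}\|h\|_{6j}^{1/6}$ then give
\[
\|\mathcal N(h(t))\|_k\le C\|h(t)\|_k^{5/4},\qquad t\ge1 .
\]
The conservation laws give $\Pi h=\Pi\mathcal N(h)=0$. For $t\ge t_0\ge1$,
\begin{equation}\label{duhamel}
h(t)=e^{(t-t_0)L}h(t_0)+\int_{t_0}^te^{(t-\tau)L}\mathcal N(h(\tau))\,d\tau .
\end{equation}
By Proposition \ref{prop linear}, the continuous function $U(t)=\sup_{t_0\le\tau\le t}e^{\beta(\tau-t_0)}\|h(\tau)\|_k$ satisfies
\[
U(t)\le C_1\|h(t_0)\|_k+C_2U(t)^{5/4},
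\]
with $C_1\ge1$ and $C_2$ independent of $\mu$. So there is $\delta>0$, independent of $\mu$, such that
\begin{equation}\label{local}
\|h(t_0)\|_k\le\delta\quad\Longrightarrow\quad\|h(t)\|_k\le2C_1\|h(t_0)\|_k\,e^{-\beta(t-t_0)}\quad\text{for }t\ge t_0 .
\end{equation}
Proposition \ref{prop entry} provides such a $t_0\le t_*$. On $[1,t_0]$ the norm $\|h\|_k$ is bounded. Hence $\|h(t)\|_k\le Ce^{-\beta t}$ for all $t\ge1$.

\emph{Proof of (b).} Take $\ep=1/4$. Since $(\sqrt{217}-5)/14<3/4$, Theorem \ref{thm gap} shows that $\beta=\lambda$ for all large $\mu$. The last estimate is then the claim.

\emph{Proof of (c).} Suppose that such a constant exists. Put $a=(\lambda'-\lambda)/2$, and choose $\ep$ so that $\beta\ge\lambda-a/8$. Let $g$ be bounded and compactly supported, with $\Pi g=0$. In the rest of the proof, constants may depend on $g$ and $\mu$.

For small $\eta>0$, the datum $F+\eta g$ is admissible and has equilibrium $F$. By Theorem \ref{thm moments}(b), the moments of the solution are bounded on $[0,\infty)$, uniformly in $\eta$. So \eqref{duhamel} and \eqref{local} hold with $t_0=0$, and they give $\|h(t)-\eta e^{tL}g\|_k\le C\eta^{5/4}e^{-\beta t}$. Consequently
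\[
\|e^{tL}g\|_0\le C\eta^{-1}e^{-\lambda't}+C\eta^{1/4}e^{-\beta t},\qquad t\ge1 .
\]
For large $t$ take $\eta=e^{-at}$. Since $g/s^2$ is bounded, we obtain $\langle e^{tL}g,g\rangle_{\mathcal H}\le Ce^{-(\lambda+a/8)t}$. Thus the spectral measure of $g$ for $-L$ is supported in $[\lambda+a/8,\infty)$. Such functions $g$ are dense in $(I-\Pi)\mathcal H$, which contradicts the definition of $\lambda$.
\end{proof}

\appendix
\section{Equilibria on the Fermi sphere}

For $\mu=\infty$, the measure $\Gamma^\infty$ is the product of $\delta(x_1+x_2-x_3-x_4)\prod dx_j$ and
\[
d\Sigma=\delta(\omega_1+\omega_2-\omega_3-\omega_4)\prod d\omega_j .
\]
By \eqref{spheres}, the pair marginals of $\Sigma$ are $2\pi\,d\omega_id\omega_j/|\omega_i\pm\omega_j|$, with the same signs as in $d_{ij}$.

\begin{lemma}\label{lem equilibria}
Let $g:\R\times\Sp\to[0,1]$ satisfy $\int|g-\one_{\{x<0\}}|\jb x\,dx\,d\omega<\infty$. Assume that $A=A'$ $\Gamma^\infty$-a.e., and that $\int(g-F)\phi\,dx\,d\omega=0$ for $\phi=1,\omega,x$. Then $g=F$ a.e.
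\end{lemma}

\begin{proof}
Put $Z(\omega)=\int(g-\one_{\{x<0\}})\,dx$. For $\Sigma$-a.e.\ quadruple of directions, the functions $g_j=g(\cdot,\omega_j)$ satisfy $A=A'$ for a.e.\ energies. The convolutions $a_{ij}=g_i*g_j$ and $\bar a_{ij}=\bar g_i*\bar g_j$ are finite and continuous, and
\begin{equation}\label{difference}
a_{ij}(e)-\bar a_{ij}(e)=\int\big(g_i(x)+g_j(e-x)-1\big)dx=Z_i+Z_j-e .
\end{equation}
Integrating $A=A'$ in $x_1$ and $x_3$, at fixed $e=x_1+x_2$, gives
\begin{equation}\label{product}
a_{12}\,\bar a_{34}=\bar a_{12}\,a_{34}.
\end{equation}

If $Z_1+Z_2<e<Z_3+Z_4$, then $\bar a_{12}>a_{12}\ge0$ and $a_{34}>\bar a_{34}\ge0$ at $e$, contradicting \eqref{product}. By symmetry, $Z_1+Z_2=Z_3+Z_4$ $\Sigma$-a.e. Integrate this identity against $Y_\ell(\omega_1)\,d\Sigma$ and use \eqref{harmonics}. The component of $Z$ of degree $\ell$ must vanish unless $2-(-1)^\ell=2\ell+1$, that is, unless $\ell\le1$. The constraints with $\phi=1,\omega$ remove these components too. Hence $Z=0$.

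Now \eqref{difference} and \eqref{product} give $a_{34}=a_{12}$ and $\bar a_{34}=\bar a_{12}$. Integrating $A=A'$ in $x_3$ only, we obtain, for a.e.\ $(\omega_1,\omega_2)$ and a.e.\ $(x_1,x_2)$,
\begin{equation}\label{two}
g_1(x_1)g_2(x_2)\,\bar a_{12}(x_1+x_2)=\bar g_1(x_1)\bar g_2(x_2)\,a_{12}(x_1+x_2).
\end{equation}

Suppose that $g_1$ vanishes on a set of positive measure. By \eqref{two}, $a_{12}$ vanishes wherever $\one_{\{g_1=0\}}*\one_{\{g_2<1\}}>0$. This includes all large $e$, because $\{x>0:g_2(x)=1\}$ has finite measure. The support of $a_{12}$ has supremum $b_1+b_2$, where $b_j=\operatorname{ess\,sup}\{x:g_j(x)>0\}$. So $b_1$ and $b_2$ are finite. Taking $x_1>b_1$ in \eqref{two}, we see that $a_{12}$ vanishes beyond $b_1+\operatorname{ess\,inf}\{g_2<1\}$. Hence $b_2\le\operatorname{ess\,inf}\{g_2<1\}$, and $Z=0$ gives $g_2=\one_{\{x<0\}}$. Exchanging the two indices, also $g_1=\one_{\{x<0\}}$. The symmetry $g(x)\mapsto\bar g(-x)$ gives the same conclusion if $g_1=1$ on a set of positive measure.

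Thus either $g=\one_{\{x<0\}}$ a.e., or $0<g<1$ a.e. The constraint with $\phi=x$ excludes the first case. In the second, put $\psi_j=\log(\bar g_j/g_j)$. By \eqref{two}, $\psi_1(x_1)+\psi_2(x_2)$ is a.e.\ a continuous function of $x_1+x_2$. So $\psi_1$ and $\psi_2$ are affine with the same slope $\alpha$. This slope does not depend on the directions, and it is positive by integrability. Since $Z=0$, we have $g=(1+e^{\alpha x})^{-1}$. The constraint with $\phi=x$ gives $\alpha=1$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AK} A. A. Abrikosov, I. M. Khalatnikov, {\em The theory of a Fermi liquid.} Rep. Prog. Phys. 22 (1959), 329--367.

\bibitem{ABL} R. Alonso, V. Bagland, B. Lods, {\em Long time dynamics for the Landau--Fermi--Dirac equation with hard potentials.} J. Differential Equations 270 (2021), 596--663.

\bibitem{AGPT} I. Ampatzoglou, I. M. Gamba, N. Pavlovi\'c, M. Taskovi\'c, {\em Moment estimates and well-posedness of the binary-ternary Boltzmann equation.} arXiv preprint, October 2022.

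\bibitem{BM} C. Baranger, C. Mouhot, {\em Explicit spectral gap estimates for the linearized Boltzmann and Landau operators with hard potentials.} Rev. Mat. Iberoamericana 21 (2005), 819--841.

\bibitem{BP} G. Baym, C. Pethick, {\em Landau Fermi-Liquid Theory.} Wiley, New York, 1991.

\bibitem{Bo} A. V. Bobylev, {\em Moment inequalities for the Boltzmann equation and applications to spatially homogeneous problems.} J. Stat. Phys. 88 (1997), 1183--1214.

\bibitem{BGP} A. V. Bobylev, I. M. Gamba, V. A. Panferov, {\em Moment inequalities and high-energy tails for Boltzmann equations with inelastic interactions.} J. Stat. Phys. 116 (2004), 1651--1682.

\bibitem{Bor} T. Borsoni, {\em Extending Cercignani's conjecture results from Boltzmann to Boltzmann--Fermi--Dirac equation.} J. Stat. Phys. 191 (2024).

\bibitem{BL} T. Borsoni, B. Lods, {\em Quantitative relaxation towards equilibrium for solutions to the Boltzmann--Fermi--Dirac equation with cutoff hard potentials.} J. Funct. Anal. 287 (2024).

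\bibitem{BS} G. A. Brooker, J. Sykes, {\em Transport properties of a Fermi liquid.} Phys. Rev. Lett. 21 (1968), 279--282.

\bibitem{Do} J. Dolbeault, {\em Kinetic models and quantum effects: a modified Boltzmann equation for Fermi--Dirac particles.} Arch. Ration. Mech. Anal. 127 (1994), 101--131.

\bibitem{EN} K.-J. Engel, R. Nagel, {\em One-Parameter Semigroups for Linear Evolution Equations.} Springer, New York, 2000.

\bibitem{GMM} M. P. Gualdani, S. Mischler, C. Mouhot, {\em Factorization of non-symmetric operators and exponential $H$-theorem.} M\'em. Soc. Math. Fr. 153 (2017).

\bibitem{JSW} H. H{\o}jgaard Jensen, H. Smith, J. W. Wilkins, {\em Exact transport coefficients for a Fermi liquid.} Phys. Lett. A 27 (1968), 532--533.

\bibitem{LaLi} L. D. Landau, E. M. Lifshitz, {\em Quantum Mechanics: Non-Relativistic Theory.} Third edition, Pergamon, Oxford, 1977.

\bibitem{LL} B. Liu, X. Lu, {\em On the convergence to equilibrium for the spatially homogeneous Boltzmann equation for Fermi--Dirac particles.} J. Stat. Phys. 190 (2023).

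\bibitem{Lu} X. Lu, {\em On spatially homogeneous solutions of a modified Boltzmann equation for Fermi--Dirac particles.} J. Stat. Phys. 105 (2001), 353--388.

\bibitem{LW} X. Lu, B. Wennberg, {\em On stability and strong convergence for the spatially homogeneous Boltzmann equation for Fermi--Dirac particles.} Arch. Ration. Mech. Anal. 168 (2003), 1--34.

\bibitem{Mo} C. Mouhot, {\em Rate of convergence to equilibrium for the spatially homogeneous Boltzmann equation with hard potentials.} Comm. Math. Phys. 261 (2006), 629--672.

\bibitem{No} L. W. Nordheim, {\em On the kinetic method in the new statistics and its application in the electron theory of conductivity.} Proc. Roy. Soc. London A 119 (1928), 689--698.

\bibitem{UU} E. A. Uehling, G. E. Uhlenbeck, {\em Transport phenomena in Einstein--Bose and Fermi--Dirac gases. I.} Phys. Rev. 43 (1933), 552--561.

\end{thebibliography}
\end{document}
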